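\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The lower density conjecture in general domains]{On the lower density conjecture for harmonic measure in general domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bishop's lower density conjecture, proved by Choi, says that the harmonic measure of a simply connected planar domain is rectifiable where its lower density is positive. We show that this extends neither to infinitely connected domains nor to higher dimensions, even if the lower density is finite and the capacity density condition holds. In the plane we construct a Cantor set of zero length whose harmonic measure is doubling and equivalent to the one-dimensional packing measure. For $n\geq3$ we give a counterexample in $\R^n$ which is homeomorphic to a ball and has lower $(n-1)$-content regular boundary.
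\end{abstract}

\maketitle

\section{Introduction}

A basic problem on the harmonic measure $\omega_\Omega$ of a domain $\Omega\subset\R^n$, $n\geq 2$, is to decide what its densities say about the geometry of $\partial\Omega$. The lower and upper $s$-densities of a measure $\mu$ are
$$
\Theta_*^s(\mu,x)=\liminf_{r\to0}\frac{\mu(B(x,r))}{r^s},\qquad
\Theta^{*s}(\mu,x)=\limsup_{r\to0}\frac{\mu(B(x,r))}{r^s}.
$$
We call $\mu$ rectifiable if $\mu\ll\HH^{n-1}$ and $\mu$ is carried by countably many Lipschitz images of $\R^{n-1}$. Both $(n-1)$-densities of a rectifiable measure are positive and finite almost everywhere. This note concerns the converse for harmonic measure.

The upper density compares $\mu$ with the Hausdorff measure $\HH^s$, and the lower density compares it with the packing measure $\PP^s$. Precisely, if $\mu$ is finite, $Z$ is a Borel set and $0<t<\infty$, then
\begin{equation}\label{eq:density}
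\begin{aligned}
\Theta^{*s}(\mu,\cdot)\leq t\text{ on }Z&\ \Longrightarrow\ \mu(Z)\lesssim t\,\HH^s(Z),\\
\Theta^{*s}(\mu,\cdot)\geq t\text{ on }Z&\ \Longrightarrow\ \mu(Z)\gtrsim t\,\HH^s(Z),
\end{aligned}
\end{equation}
and both implications also hold with $\Theta^s_*$ and $\PP^s$ in place of $\Theta^{*s}$ and $\HH^s$, see \cite[Proposition 2.2]{Fal}.

For simply connected planar domains the picture is complete. By McMillan's theorem \cite{McM}, almost every boundary point is a cone point or a twist point, and $\omega_\Omega$ is rectifiable on the cone points. At almost every twist point the upper density is infinite, by work of Makarov \cite{Mak} and Pommerenke \cite{Pom}. Bishop's lower density conjecture \cite{Bis} asserts that the lower density vanishes at almost every twist point, and it was proved by Choi \cite{Cho}. Equivalently, $\omega_\Omega$ is rectifiable on the set where $\Theta^1_*(\omega_\Omega,\cdot)>0$.

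For arbitrary domains in any dimension, Azzam, Hofmann, Martell, Mayboroda, Mourgoglou, Tolsa and Volberg \cite{AHM} proved that $\omega_\Omega|_E$ is rectifiable whenever $E\subset\partial\Omega$, $\HH^{n-1}(E)<\infty$ and $\omega_\Omega|_E\ll\HH^{n-1}$. By \eqref{eq:density}, this gives that
\begin{equation}\label{eq:upper}
\omega_\Omega\text{ is rectifiable on }\{x:0<\Theta^{*\,n-1}(\omega_\Omega,x)<\infty\}.
\end{equation}
Less is known about the lower density. Recently, Lloret and Tolsa \cite{LT} showed that the density ratios have arbitrarily large oscillations at almost every point where the lower density vanishes. The lower density may also be infinite almost everywhere, as it is for the complement of the ternary Cantor set. So, for general domains, the lower density conjecture takes the following form.

\begin{question}
Is $\omega_\Omega$ rectifiable on $\{x:0<\Theta^{n-1}_*(\omega_\Omega,x)<\infty\}$?
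\end{question}

In other words, does the theorem of \cite{AHM} remain true if its hypotheses are stated with $\PP^{n-1}$? The answer is yes when $\partial\Omega$ is $(n-1)$-Ahlfors regular, since then $\PP^{n-1}$ and $\HH^{n-1}$ are comparable on $\partial\Omega$. To our knowledge, the general question had not been answered in any dimension.

Two kinds of examples are close to ours. David, Jeznach and Julia \cite{DJJ}, for small $s$, and Cai, Jeznach and Tolsa \cite{CJT}, for all $0<s<1$, constructed planar Cantor sets whose harmonic measure is comparable to $\HH^s$. By \cite{AHM}, there is no unrectifiable example of this kind for $s=1$. On the packing side, Guill\'en-Mola \cite{GM} used Cantor sets with increasingly lacunary scales to obtain harmonic measures of packing dimension $n$. These sets fail the capacity density condition.

We answer the question in the negative, with boundaries that are thick at all locations and scales. A compact set $X$ is lower $s$-content regular if $\HH^s_\infty(X\cap B(x,r))\geq cr^s$ for some $c>0$, all $x\in X$ and all $0<r\leq\diam X$. For $s>n-2$ this implies the capacity density condition. A measure $\mu$ is doubling on $X$ if $\mu(B(x,2r))\leq C\mu(B(x,r))$ for all $x\in X$ and $r>0$. Two measures are equivalent if they have the same null sets.

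\begin{theorem}\label{thm:plane}
There is a Cantor set $K\subset\C$ such that the harmonic measure $\omega$ of $\C\setminus K$ with pole at infinity has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\omega(B(x,r))\gtrsim r$ for all $x\in K$ and $0<r\leq1$.
\item $\Theta^1_*(\omega,x)<\infty$ and $\Theta^{*1}(\omega,x)=\infty$ for $\omega$-almost every $x$.
\item $\HH^1(K)=0$, $0<\PP^1(K)<\infty$, and $\omega$ is equivalent to $\PP^1|_K$. Every rectifiable curve is $\omega$-null.
\item $\omega$ is doubling on $K$, and $K$ is lower $s$-content regular for every $0<s<1$.
\end{enumerate}
\end{theorem}

The boundary of a bounded simply connected planar domain is lower $1$-content regular. The next result shows that this property does not suffice for Choi's theorem, and that in higher dimensions it does not help to assume that the domain is a topological ball.

\begin{theorem}\label{thm:space}
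For every $n\geq2$ there are a bounded domain $\Omega\subset\R^n$ with lower $(n-1)$-content regular boundary and a compact set $E\subset\partial\Omega$ such that $\HH^{n-1}(E)=0<\omega_\Omega(E)$ and
$$
0<\Theta^{n-1}_*(\omega_\Omega,x)<\infty\quad\text{for $\omega_\Omega$-almost every }x\in E.
$$
Moreover, $\PP^{n-1}(E)<\infty$ and $\omega_\Omega|_E$ is equivalent to $\PP^{n-1}|_E$. If $n\geq3$, then $\Omega$ is homeomorphic to a ball.
\end{theorem}

The two theorems cannot be merged, by the following simple consequence of \eqref{eq:upper}. In particular, the range $s<1$ in Theorem~\ref{thm:plane} is sharp.

\begin{proposition}\label{prop:sharp}
Let $\Omega\subset\R^n$ be a domain with compact, lower $(n-1)$-content regular boundary. If $\omega_\Omega$ is doubling on $\partial\Omega$, then it is rectifiable on $\{x:0<\Theta^{n-1}_*(\omega_\Omega,x)<\infty\}$.
\end{proposition}

We obtain $K$ by repeatedly replacing a closed curve with a necklace of many small closed curves. As in \cite{GM}, the scales are increasingly lacunary, and we bound the measure of balls from above only at one radius per generation. To keep $K$ thick, the small curves must be comparable in size to the gaps between them. Opening the gaps raises the density by a definite factor, which has to be recovered before the next generation without ever letting the density become small.

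We recover it with pseudocircles. These are the rectifiable Jordan curves of Keldysh and Lavrentiev \cite{KL} on which harmonic measure is a constant multiple of arc length, and they can be much longer than their diameter. The successive necklaces are produced by a composition of polynomials, so the harmonic measure of every piece is known exactly, as in Brolin's theorem for Julia sets \cite{Bro}.

Section~\ref{sec:construction} contains the construction of $K$. We estimate its harmonic measure in Section~\ref{sec:measure} and its Hausdorff content in Section~\ref{sec:content}. The three results above are proved in Section~\ref{sec:proofs}.

\subsection*{Notation}
We write $a\lesssim b$ for $a\leq Cb$, and $a\approx b$ for $a\lesssim b\lesssim a$. Unless we say otherwise, constants depend only on $n$ and on the map $f$ fixed in Lemma~\ref{lem:f}. In particular, they never depend on the generation. Balls are open, and $\D$ is the unit disc. The null sets of harmonic measure do not depend on the pole, which we usually omit.

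\section{Construction of \texorpdfstring{$K$}{K}}\label{sec:construction}

\subsection{A pseudocircle for the logarithmic metric}

We need a pseudocircle for the metric $|dz|/|z|$. Following Duren, Shapiro and Shields \cite{DSS}, we build it from a singular inner function and a univalence criterion. The use of a covering map to produce the inner function comes from \cite{AAN}.

The criterion is Becker's \cite{Bec}: if $f(\zeta)=c\zeta+c_0+O(1/\zeta)$, $c\neq0$, is holomorphic and locally injective in $\{|\zeta|>1\}$, and
\begin{equation}\label{eq:Becker}
(|\zeta|^2-1)\,|\zeta f''(\zeta)/f'(\zeta)|\leq 1/2\quad\text{for }|\zeta|>1,
\end{equation}
then $f$ extends to a quasiconformal homeomorphism of $\C$.

\begin{lemma}\label{lem:f}
There are a quasiconformal homeomorphism $f:\C\to\C$, conformal in $\{|\zeta|>1\}$, and a holomorphic function $S$ in $\{|\zeta|>1\}$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
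\item $0<|f(\zeta)|<1$ for $|\zeta|\leq4$;
\item $0<|S|<1$, $\lim_{R\downarrow1}|S(Re^{i\theta})|=1$ for almost every $\theta$, and $\liminf_{|\zeta|\downarrow1}|S(\zeta)|=0$;
\item $\big|\log|f'(\zeta)/f(\zeta)|-\log|S(\zeta)|\big|\lesssim|\zeta|-1$ for $1<|\zeta|\leq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We fix a small $\delta\in(0,1)$ and let $a=8/\delta$. Until $\delta$ is chosen, $C$ denotes absolute constants. Put
$$
v_0=-\log a,\qquad \Lambda=v_0+\delta\big(\tfrac{1+i}2+\Z+i\Z\big),\qquad H=\{\operatorname{Re}v<0\}\setminus\Lambda,
$$
and let $b:\D\to H$ be a universal covering map with $b(0)=v_0$. Since $b$ takes values in a half-plane, it has finite radial limits almost everywhere. These lie in $\partial H$, because $b$ is a covering. By the Riesz uniqueness theorem, each point of $\Lambda$ is a radial limit only on a null set. Hence $e^b$ is an inner function.

The disc $B(v_0,\delta/2)\subset H$ carries a branch of $b^{-1}$ sending $v_0$ to $0$. Let $\kappa=\log\frac{a^2}{a^2-1}\leq 2/a^2$. By the Schwarz lemma, there is $w_0$ with $b(w_0)=v_0+\kappa$ and $|w_0|\leq2\kappa/\delta<1/a$. Take an automorphism $M$ of $\D$ with $M(1/a)=aw_0$, and define
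$$
h(w)=b(wM(w)),\qquad T(w)=(a-w)e^{h(w)},\qquad S(\zeta)=e^{h(1/\zeta)}.
$$
The function $e^h$ is inner, nonconstant and zero-free. It is not bounded below, since otherwise $e^{-h}$ would also be inner. This proves (ii). Our choices also give
$$
T(0)=T(1/a)=1.
$$

The range of $h$ contains no disc of radius $\delta$, so $(1-|w|)|h'(w)|\leq C\delta$ by Bloch's theorem. Thus $(1-|w|)|T'/T|\leq C\delta$, and $|\log T(w)|\leq C\delta\log\frac1{1-|w|}$. For small $\delta$, Bernoulli's inequality gives
$$
|T(w)-1|\leq(1-|w|)^{-C\delta}-1\leq\frac{C\delta}{1-|w|}.
$$
The function $q(w)=(T(w)-1)/(1-aw)$ is holomorphic in $\D$ and vanishes at $0$. For a constant $c>0$ and $|\zeta|>1$, let
$$
f(\zeta)=c\,(\zeta-a)\exp\Big(-\int_0^{1/\zeta}\frac{q(w)}w\,dw\Big).
$$
Write $w=1/\zeta$. Differentiating, we find that $f'$ has no zeros and that
\begin{equation}\label{eq:logder}
\frac{f'(\zeta)}{f(\zeta)}=\frac{T(w)}{\zeta-a}=\frac{a-1/\zeta}{\zeta-a}\,S(\zeta),
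\qquad
\frac{\zeta f''(\zeta)}{f'(\zeta)}=q(w)-\frac{wT'(w)}{T(w)}.
\end{equation}
Call the last expression $\alpha(w)$. Since $q'(0)=T'(0)$, it vanishes to second order at $0$. For $|w|\geq1/2$ we have $|1-aw|\geq1$, and so $|\alpha(w)|\leq C\delta/(1-|w|)$. By the maximum principle for $\alpha(w)/w^2$,
$$
|\alpha(w)|\leq \frac{C\delta|w|^2}{1-|w|}\quad\text{for all }w\in\D.
$$
Hence \eqref{eq:Becker} holds if $\delta$ is small, and $f$ has a quasiconformal extension to $\C$. Its only zero is $a>4$, so (i) holds if $c$ is small. Finally, (iii) follows from \eqref{eq:logder}, because $|a-1/\zeta|=|\zeta-a|$ when $|\zeta|=1$.
\end{proof}

From now on $f$ and $S$ are fixed, and we write
$$
U_t=f(B(0,t)).
$$
Note that $|z|\approx1$ on $U_4$, and that $|f'(\zeta)|\approx|S(\zeta)|$ for $1<|\zeta|\leq2$. Being quasiconformal in $\C$, the map $f$ is quasisymmetric \cite[Chapter 3]{AIM}: there is an increasing homeomorphism $\eta$ of $[0,\infty)$ such that
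$$
|f(\zeta)-f(\xi)|\leq\eta(t)|f(\zeta')-f(\xi)|\quad\text{whenever }|\zeta-\xi|\leq t|\zeta'-\xi|.
$$

\subsection{Replacing a curve with a necklace}

The next lemma provides the maps of one generation.

\begin{lemma}\label{lem:necklace}
Let $1<R\leq3/2$, let $N$ be large enough depending on $R$, and put $\zeta_j=Re^{2\pi ij/N}$ and $s_j=|S(\zeta_j)|$ for $j\in\Z/N\Z$. There is a polynomial $P$ of degree $N$, with $|P|\leq2$ on $\overline{U_R}$, which has holomorphic inverse branches
$$
\psi_j:U_3\to U_R\setminus\overline{U_1},\qquad j\in\Z/N\Z,
$$
with pairwise disjoint images. For all $w,w'\in U_3$,
\begin{gather}
|f^{-1}(\psi_j(w))-\zeta_j|\leq C/N\leq 1/10,\label{eq:position}\\
\Big|\log\Big|\frac{w\psi_j'(w)}{\psi_j(w)}\Big|-\log\frac{s_j}N\Big|\leq C(R-1),\label{eq:derivative}\\
|\psi_j(w)-\psi_{j+1}(w')|\leq Cs_j/N,\qquad s_{j+1}\leq2s_j,\label{eq:neighbors}
\end{gather}
where $C$ does not depend on $R$ or $N$.
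\end{lemma}

\begin{proof}
The function $g=f^{-1}/R$ is holomorphic outside $\overline{U_1}$ and has a simple pole at infinity. Let $P$ be the polynomial part of $g^N$, that is, the Faber polynomial of $\overline{U_R}$. Fix $1<\rho<\rho'<R$. Cauchy's formula on $\partial U_\rho$ gives
$$
|P-g^N|\leq C_R(\rho/R)^N\quad\text{outside }U_{\rho'}.
$$
So, for large $N$, we have $|P|\leq2$ on $\partial U_R$, and hence on $\overline{U_R}$. Moreover, as $N\to\infty$,
$$
P\big(f(\zeta_je^{u/N})\big)\to e^u
$$
locally uniformly in $u\in\C$ and uniformly in $j$.

Fix a branch of the logarithm in $U_4$. By Rouch\'e's theorem, for large $N$ and $w\in U_{7/2}$, the equation $P(f(\zeta_je^{u/N}))=w$ has exactly one solution $u_j(w)$ with $|u_j(w)-\log w|<1$. The functions $u_j$ are holomorphic and converge to $\log$ as $N\to\infty$, uniformly in $w$ and $j$. Hence their derivatives converge uniformly on $U_3$. Define
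$$
\psi_j(w)=f\big(\zeta_je^{u_j(w)/N}\big).
$$
Then $P\circ\psi_j$ is the identity and \eqref{eq:position} holds. Since $\log|w|$ is negative on $\overline{U_3}$, the set $\psi_j(U_3)$ lies in $U_R\setminus\overline{U_1}$ for large $N$. If $\psi_j(w)=\psi_{j'}(w')$, then $w=w'$ and $u_j(w)-u_{j'}(w)\in2\pi i(j'-j+N\Z)$. This forces $j=j'$, so the images are disjoint.

The functions $f'$ and $S$ are continuous and zero-free near the circle $|\zeta|=R$. This gives \eqref{eq:neighbors} for large $N$, and also
$$
\frac{w\psi_j'(w)}{\psi_j(w)}=\frac{1+o(1)}N\,\frac{\zeta_jf'(\zeta_j)}{f(\zeta_j)}.
$$
Now \eqref{eq:derivative} follows from Lemma~\ref{lem:f}(iii).
\end{proof}

\subsection{The Cantor set}

By Lemma~\ref{lem:f}(ii), for each $k\geq1$ we can choose $R_k\in(1,1+2^{-k}]$ so that the mean of $1-|S|$ on the circle $|\zeta|=R_k$ is less than $2^{-k}$. We apply Lemma~\ref{lem:necklace} with $R=R_k$ and a large $N=N_k\geq2^k$, and denote the resulting objects by $P_k$, $\psi_{k,j}$, $\zeta_{k,j}$ and $s_{k,j}$. We take $N_k$ so large that
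\begin{equation}\label{eq:mean}
\frac1{N_k}\sum_j(1-s_{k,j})\leq2^{-k}.
\end{equation}

Let $W_k$ be the set of words $I=(j_1,\dots,j_k)$ with $j_l\in\Z/N_l\Z$. We write $|I|=k$, and $Ij$ for the word $I$ followed by $j$. Define
$$
\Psi_I=\psi_{1,j_1}\circ\dots\circ\psi_{k,j_k},\qquad Q_k=P_k\circ\dots\circ P_1,
$$
$$
m_k=\frac1{N_1\cdots N_k},\qquad p_I=s_{1,j_1}\cdots s_{k,j_k}\leq 1,\qquad \ell_I=m_kp_I.
$$
For $k=0$ the maps are the identity and the numbers are $1$. The maps $\Psi_I$, $I\in W_k$, are all the inverse branches of $Q_k$ on $U_3$, and their images are disjoint. Therefore
$$
L_k=Q_k^{-1}\big(\overline{U_{R_{k+1}}}\big)=\bigcup_{I\in W_k}\Psi_I\big(\overline{U_{R_{k+1}}}\big)
$$
is a decreasing sequence of compact subsets of $\D$. We set
$$
K=\bigcap_{k\geq0}L_k,\qquad K_I=K\cap\Psi_I(U_3).
$$

Since $\sum_k(R_k-1)\leq1$, the chain rule and \eqref{eq:derivative} give $|\Psi_I'|\approx\ell_I$ in $U_3$. The maps $\Psi_I$ are injective, so Koebe's theorems, applied on discs of a fixed radius centered in $\overline{U_2}$, give
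\begin{equation}\label{eq:bilip}
|\Psi_I(w)-\Psi_I(w')|\approx\ell_I|w-w'|\quad\text{for }w,w'\in\overline{U_2}.
\end{equation}
In particular, the maps $F_I=\Psi_I\circ f$ are uniformly quasisymmetric on $\overline{B(0,2)}$. By \eqref{eq:position} and \eqref{eq:bilip}, we have $\diam K_I\approx\ell_I\leq m_{|I|}$. Thus $K$ is a Cantor set, and its points $x$ correspond bijectively to sequences of digits $(j_k(x))_{k\geq1}$.

We record two more estimates. If $x\in K_I$, then $|F_I^{-1}(x)|\leq3/2$. By the uniform continuity of $f^{-1}$ on $\overline{U_3}$ and Koebe's one-quarter theorem, there is $c_0\in(0,1)$ such that
\begin{equation}\label{eq:separation}
B(x,c_0\ell_I)\subset F_I\big(B(F_I^{-1}(x),1/2)\big),\quad\text{and so}\quad K\cap B(x,c_0\ell_I)\subset K_I.
\end{equation}
By \eqref{eq:neighbors} and \eqref{eq:bilip}, there is $A\geq1$ such that, for all $I$ and $j$,
\begin{equation}\label{eq:A}
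\diam\Psi_I(\overline{U_2})<A\ell_I,\qquad \diam\big(K_{Ij}\cup K_{I(j+1)}\big)<A\ell_{Ij}.
\end{equation}

\section{Harmonic measure of \texorpdfstring{$K$}{K}}\label{sec:measure}

\subsection{The Green function}

We first show that all the pieces of one generation have the same harmonic measure.

\begin{lemma}\label{lem:Green}
The set $K$ has positive capacity. The Green function $G$ and the harmonic measure $\omega$ of $\C\setminus K$ with pole at infinity satisfy
$$
G\lesssim m_{k+1}\text{ on }L_k,\qquad \omega(K_I)=m_k\text{ for }I\in W_k.
$$
\end{lemma}

\begin{proof}
The function
$$
G_k=m_k\log^+\big(|f^{-1}\circ Q_k|/R_{k+1}\big)
$$
is continuous, vanishes exactly on $L_k$, is harmonic elsewhere, and equals $\log|z|+O(1)$ at infinity. So it is the Green function of $\C\setminus L_k$. On $L_{k-1}$ we have $|Q_k|\leq2$, and hence $G_k\lesssim m_k$. By the maximum principle,
$$
0\leq G_k-G_{k-1}\lesssim m_k\quad\text{in }\C.
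$$
Thus $G_k$ converges uniformly to a function $G$, which vanishes exactly on $K$ and is the Green function of $\C\setminus K$. Summing the last estimate gives the bound on $L_k$.

The measures $\omega_k=\frac1{2\pi}\Delta G_k$ converge weakly to $\omega=\frac1{2\pi}\Delta G$. For $I\in W_k$, the function $G_k\circ\Psi_I$ is $m_k$ times the Green function of $\C\setminus\overline{U_{R_{k+1}}}$. So $\omega_k(\Psi_I(U_3))=m_k$. Summing over descendants gives $\omega_l(\Psi_I(U_3))=m_k$ for all $l\geq k$. All these measures are supported on $L_k$, so we may let $l\to\infty$.
\end{proof}

In other words, the digits $j_k(x)$ are independent and uniformly distributed with respect to $\omega$.

\subsection{Densities}

The lower bound below uses that $|S|<1$. The other two properties of $S$ enter in Lemma~\ref{lem:densities}.

\begin{lemma}\label{lem:lower}
If $x\in K_I$ and $0<r\leq\ell_I$, then $\omega(B(x,r))\gtrsim r/p_I$.
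\end{lemma}

\begin{proof}
Let $\sigma=r/(Ap_I)\leq m_{|I|}$, and choose $l>|I|$ with $m_l<\sigma\leq m_{l-1}$. Then $t=\lfloor\sigma/m_l\rfloor$ satisfies $1\leq t\leq N_l$. Let $x\in K_{Jj}$ with $J\in W_{l-1}$. For all $j'$ we have $\ell_{Jj'}\leq m_lp_I$. So, by \eqref{eq:A}, all points of the $t$ sets $K_{Jj},\dots,K_{J(j+t-1)}$ are at distance less than $tAm_lp_I\leq r$ from $x$. Hence $\omega(B(x,r))\geq tm_l\geq\sigma/2$.
\end{proof}

\begin{lemma}\label{lem:densities}
For $\omega$-almost every $x$ we have $\Theta^1_*(\omega,x)<\infty$ and $\Theta^{*1}(\omega,x)=\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:mean}, the function $\sum_k(1-s_{k,j_k(x)})$ is $\omega$-integrable. So, for almost every $x$,
$$
p(x)=\prod_{k\geq1}s_{k,j_k(x)}>0.
$$
If $x\in K_I$, then \eqref{eq:separation} gives $\omega(B(x,c_0\ell_I))\leq m_{|I|}\leq\ell_I/p(x)$. Therefore $\Theta^1_*(\omega,x)\leq1/(c_0p(x))<\infty$.

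For the upper density, let $\varepsilon>0$. By Lemma~\ref{lem:f}, there is $\xi$ with $|\xi|=1+d$, $0<d<1/10$, and $|f'(\xi)|\leq\varepsilon$. By Koebe's distortion theorem, $\diam f(B(\xi,d/2))\lesssim\varepsilon d$. By quasisymmetry the same holds for $f(B(\xi,3d))$, and so
$$
\diam F_I(B(\xi,3d))\lesssim\varepsilon d\,m_{k-1}\quad\text{for }I\in W_{k-1}.
$$
Let $J_k=\{j:\zeta_{k,j}\in B(\xi,2d)\}$. For all large $k$ we have $\#J_k\gtrsim dN_k$, and \eqref{eq:position} gives $K_{Ij}\subset F_I(B(\xi,3d))$ for $j\in J_k$. Hence, for such $k$,
$$
\omega\big(B(x,C\varepsilon d\,m_{k-1})\big)\gtrsim d\,m_{k-1}\quad\text{whenever }j_k(x)\in J_k.
$$
The events $\{j_k(x)\in J_k\}$ are independent and have probability $\gtrsim d$. By the Borel--Cantelli lemma, infinitely many of them occur almost surely. Thus $\Theta^{*1}(\omega,x)\gtrsim1/\varepsilon$ almost everywhere, and we let $\varepsilon\to0$ along a sequence.
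\end{proof}

\subsection{The doubling property}

\begin{lemma}\label{lem:doubling}
The measure $\omega$ is doubling on $K$.
\end{lemma}

\begin{proof}
Let $x\in K$. By Lemma~\ref{lem:lower} for the empty word, we may assume that $2r\leq c_0$. Choose $k$, $I\in W_{k-1}$ and $j$ so that $x\in K_{Ij}$ and $c_0\ell_{Ij}<2r\leq c_0\ell_I$. Put $\xi=F_I^{-1}(x)$ and
$$
t=\sup\{|F_I^{-1}(y)-\xi|:y\in B(x,2r)\}.
$$
By \eqref{eq:separation}, this is well defined and $t\leq1/2$. By quasisymmetry, $F_I(B(\xi,c_1t))\subset B(x,r)$ for a constant $c_1>0$.

Each set $F_I^{-1}(K_{Ij'})$ lies within $C/N_k$ of $\zeta_{k,j'}$, by \eqref{eq:position}. Counting these points gives
$$
\omega(B(x,2r))\lesssim(1+tN_k)m_k.
$$
If $tN_k$ exceeds a large constant, the same count gives $\omega(B(x,r))\gtrsim tN_km_k$. Otherwise we use Lemma~\ref{lem:lower} for the word $Ij$, which gives $\omega(B(x,r))\gtrsim\ell_{Ij}/p_{Ij}=m_k$.
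\end{proof}

\section{Hausdorff content}\label{sec:content}

\subsection{The content of a necklace}

For every word $I$, fix $x_I\in K_I$ and let $B_I=B(x_I,A\ell_I)$. By \eqref{eq:A}, we have $\Psi_I(\overline{U_2})\subset B_I$ and $x_{I(j+1)}\in B_{Ij}$.

\begin{lemma}\label{lem:chain}
Let $0<s\leq1$, $I\in W_{k-1}$, $x\in K_{Ij}$ and $2A\ell_{Ij}\leq r\leq2A\ell_I$. Suppose that $X\subset\C$ satisfies $\HH^s_\infty(X\cap B_{Ij'})\geq\gamma\ell_{Ij'}^s$ for all $j'$. Then
$$
\HH^s_\infty(X\cap B(x,r))\gtrsim\min\{r^s,\gamma r\rho^{s-1}\},\quad\text{where }\rho=\min\{r,\ell_I/N_k\}.
$$
\end{lemma}

\begin{proof}
Note that $x\in B_{Ij}\subset B(x,r)$. List the balls $B_{Ij},B_{I(j+1)},\dots$, stopping just before the first one that is not contained in $B(x,r)$, or when all $N_k$ have been listed. Each listed ball $B_{Ij'}$ has $\ell_{Ij'}\leq\rho$, and their union $V$ is connected.

We claim that $\diam V\gtrsim r$. If all balls are listed, this holds because $V\supset K_I$. Otherwise, let $B_{Ij'}$ be the last one. Both $x$ and $x_{I(j'+1)}$ lie in $V$, and $\ell_{I(j'+1)}\leq2\ell_{Ij'}$ by \eqref{eq:neighbors}. So
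$$
r\leq|x-x_{I(j'+1)}|+A\ell_{I(j'+1)}\leq2\diam V.
$$

Now cover $X\cap B(x,r)$ by sets $Y_\nu$ of diameters $d_\nu$. Call a listed ball large if its radius exceeds $d_\nu$ for every $Y_\nu$ that meets it. Every other listed ball lies in the $2d_\nu$-neighborhood of some $Y_\nu$. Select a family $\mathcal B$ of large balls whose doubles are disjoint and whose tenfold dilates cover all the large balls. Since $V$ is connected,
$$
r\lesssim\HH^1_\infty(V)\lesssim\sum_\nu d_\nu+\sum_{B_{Ij'}\in\mathcal B}\ell_{Ij'}.
$$
If the first sum is $\gtrsim r$, then $\sum_\nu d_\nu^s\gtrsim r^s$. Otherwise the second sum is $\gtrsim r$. No $Y_\nu$ meets two balls of $\mathcal B$, so in this case
\[
\sum_\nu d_\nu^s\geq\gamma\sum_{B_{Ij'}\in\mathcal B}\ell_{Ij'}^s\gtrsim\gamma r\rho^{s-1}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:content}
The set $K$ is lower $s$-content regular for every $0<s<1$.
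\end{lemma}

\begin{proof}
Fix $l$, and for $k\leq l$ let
$$
\gamma_k=\min_{I\in W_k}\ell_I^{-s}\,\HH^s_\infty(L_l\cap\Psi_I(U_3)).
$$
For $k=l$ these sets are continua of diameter $\approx\ell_I$, so $\gamma_l\gtrsim1$. Lemma~\ref{lem:chain} with $r=2A\ell_I$ gives
$$
\gamma_{k-1}\geq c\min\{1,\gamma_kN_k^{1-s}\}.
$$
We have $cN_k^{1-s}\geq1$ for all but finitely many $k$. Hence all the $\gamma_k$ are bounded below by some $\gamma(s)>0$ independent of $l$. An open cover of $K_I$ also covers $L_l\cap\Psi_I(U_3)$ for large $l$, so $\HH^s_\infty(K_I)\geq\gamma(s)\ell_I^s$ for every $I$. Given $x\in K$ and $0<r\leq2A$, we choose $I$ and $j$ as in Lemma~\ref{lem:chain} and apply it with $X=K$. Since $\rho\leq r$, the lemma follows.
\end{proof}

\subsection{Reaching the exponent one}

We now add an arc inside each necklace. These arcs supply the missing content, and the necklaces shield them from harmonic measure. Fix a closed segment $\Gamma\subset U_1$, and let
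$$
\Gamma_I=\Psi_I(\Gamma),\qquad \widetilde K=K\cup\bigcup_I\Gamma_I,\qquad D=\D\setminus\widetilde K.
$$
If $|I|=k$, then $\Gamma_I\subset L_k\setminus L_{k+1}$. So $\widetilde K$ is the decreasing intersection of the sets $L_k\cup\bigcup_{|I|<k}\Gamma_I$, each of which is a finite disjoint union of closed Jordan domains and Jordan arcs. Hence $\widetilde K$ is compact and $D$ is a domain. By Baire's theorem, $\widetilde K$ has empty interior.

\begin{lemma}\label{lem:contentone}
The set $\widetilde K$ is lower $1$-content regular.
\end{lemma}

\begin{proof}
We have $\HH^1_\infty(\widetilde K\cap B_I)\geq\diam\Gamma_I\gtrsim\ell_I$. So Lemma~\ref{lem:chain} with $s=1$ gives the estimate for balls centered in $K$. Let $x\in\Gamma_I$. If $r\leq2A\ell_I$, we use that $\Gamma_I$ is a continuum of diameter $\gtrsim r$. If $r>2A\ell_I$, we use that $B(x,r)\supset B(x_I,r/2)$.
\end{proof}

We will need the following standard fact.

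\begin{lemma}\label{lem:local}
Let $\Omega\subset\Omega'$ be domains with nonpolar complements, and let $O$ be an open set with $\Omega\cap O=\Omega'\cap O$. Then $\omega_\Omega$ and $\omega_{\Omega'}$ are equivalent on $O$.
\end{lemma}

\begin{proof}
With a common pole, $\omega_\Omega\leq\omega_{\Omega'}$ on $O$. Conversely, a Brownian path that leaves $\Omega'$ at a point of $Z\subset O$ stays in $\Omega'\cap O\subset\Omega$ from some rational time until it leaves. If $Z$ is $\omega_\Omega$-null, this has probability zero by the Markov property.
\end{proof}

\begin{lemma}\label{lem:shield}
The measure $\omega_D|_K$ is equivalent to $\omega$.
\end{lemma}

\begin{proof}
Since $D\subset\C\setminus K$, we have $\omega_D|_K\ll\omega$. For the converse, let $\widetilde G_k$ and $\sigma_k=\frac1{2\pi}\Delta\widetilde G_k$ be the Green function and the harmonic measure, with pole at infinity, of the complement of $K\cup\bigcup_{|I|\geq k}\Gamma_I$. By the maximum principle, $0\leq\widetilde G_k\leq G$ and $\sigma_k|_K\leq\omega$.

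Fix a nonnegative $\chi\in C_c^\infty(U_1)$ equal to $1$ on $\Gamma$. Let $I\in W_l$ with $l\geq k$. Since $\Psi_I(U_1)\subset L_l$, Lemma~\ref{lem:Green} gives
$$
\sigma_k(\Gamma_I)\leq\int\chi\circ\Psi_I^{-1}\,d\sigma_k=\frac1{2\pi}\int_{U_1}(\widetilde G_k\circ\Psi_I)\,\Delta\chi\lesssim m_{l+1}.
$$
There are $1/m_l$ such words, so
$$
1-\sigma_k(K)\lesssim\sum_{l\geq k}\frac1{N_{l+1}}\leq2^{-k}.
$$
Now let $Z\subset K$ be a Borel set with $\omega_D(Z)=0$. Lemma~\ref{lem:local}, with $O=\D\setminus\bigcup_{|I|<k}\Gamma_I$, gives $\sigma_k(Z)=0$. Thus $\omega(K\setminus Z)\geq\sigma_k(K)\to1$, and $\omega(Z)=0$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We use the following consequence of \eqref{eq:density} twice.

\begin{lemma}\label{lem:packing}
Let $\mu$ be a finite measure and $E$ a Borel set with $\mu(E)>0$. Suppose that $\Theta^s_*(\mu,\cdot)\geq c>0$ everywhere on $E$, and that $\Theta^s_*(\mu,\cdot)<\infty=\Theta^{*s}(\mu,\cdot)$ at $\mu$-almost every point of $E$. Then $\HH^s(E)=0$, $0<\PP^s(E)<\infty$, and $\mu|_E$ is equivalent to $\PP^s|_E$.
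\end{lemma}

\begin{proof}
The lower bound on the densities gives $\PP^s|_E+\HH^s|_E\lesssim c^{-1}\mu|_E$. The finiteness of the lower density gives $\mu|_E\ll\PP^s$. The set where the upper density is infinite is $\HH^s$-null. The rest of $E$ is $\mu$-null, and so it is $\HH^s$-null too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Part (a) is Lemma~\ref{lem:lower} for the empty word, (b) is Lemma~\ref{lem:densities}, and (d) consists of Lemmas~\ref{lem:doubling} and~\ref{lem:content}. The first sentence of (c) follows from Lemma~\ref{lem:packing}. If $\Sigma$ is a nondegenerate rectifiable curve, then $\HH^1|_\Sigma$ has lower density at least $1$ at every point of $\Sigma$. So $\PP^1(K\cap\Sigma)\lesssim\HH^1(K\cap\Sigma)=0$, and $\omega(\Sigma)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:space}]
If $n=2$, let $\Omega=D$, $E=K$ and $\mu=\omega$. If $n\geq3$, write $\R^n=\C\times\R^{n-2}$ and let
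$$
\Omega=\big(\D\times(0,2)^{n-2}\big)\setminus\big(\widetilde K\times[0,1]^{n-2}\big),\qquad E=K\times[\tfrac13,\tfrac23]^{n-2}.
$$
In this case, let $\mu$ be the product of $\omega$ with Lebesgue measure on $(0,1)^{n-2}$.

We first check that $\Omega$ is homeomorphic to a ball for $n\geq3$. Put $V=\D\times(0,2)^{n-3}$ and $X=\widetilde K\times[0,1]^{n-3}$, so that
$$
\Omega=\{(v,t):v\in V,\ \mathbf 1_X(v)<t<2\}.
$$
The continuous functions $\varphi_l(v)=2^{-l-1}+(1-l\dist(v,X))_+$, $l\geq0$, decrease strictly to $\mathbf 1_X$, and $\varphi_0=3/2$. Send $(v,-l)$ to $(v,\varphi_l(v))$ and $(v,1)$ to $(v,2)$, and interpolate linearly in the last variable. This gives a continuous bijection from the open convex set $V\times(-\infty,1)$ onto $\Omega$. It is a homeomorphism by invariance of domain.

For all $n\geq2$, the set $\partial\Omega$ is the union of $\widetilde K\times[0,1]^{n-2}$ and the boundary of a convex body. Both sets are lower $(n-1)$-content regular. For the first one, Lemma~\ref{lem:contentone} and Frostman's lemma give, in each closed disc of small radius $r$ centered in $\widetilde K$, a measure on $\widetilde K$ with linear growth and mass $\gtrsim r$. We then take its product with Lebesgue measure on a cube of side $r$.

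Next we claim that $\omega_\Omega|_E$ is equivalent to $\mu|_E$. For $n=2$ this is Lemma~\ref{lem:shield}. For $n\geq3$, Lemma~\ref{lem:local} lets us replace $\Omega$ with $\Omega_0=D\times(0,1)^{n-2}$. Let $(z_0,y_0)$ be the pole, let $\beta$ be a planar Brownian motion started at $z_0$, and let $\tau$ be its exit time from $D$. Let $q_t(y_0,y)>0$ be the transition density of Brownian motion killed on leaving $(0,1)^{n-2}$. The coordinates of Brownian motion are independent, so for Borel sets $Z\subset E$,
$$
\omega_{\Omega_0}(Z)=\mathbb E\int\mathbf 1_Z(\beta_\tau,y)\,q_\tau(y_0,y)\,dy.
$$
This vanishes exactly when $Z$ is null for the product of $\omega_D$ and Lebesgue measure. The claim now follows from Lemma~\ref{lem:shield}.

For $x=(z,y)\in E$ and $0<r<1/3$, we have
$$
r^{n-2}\omega(B(z,r/2))\lesssim\mu(B(x,r))\lesssim r^{n-2}\omega(B(z,r)).
$$
So, by Theorem~\ref{thm:plane}, Lemma~\ref{lem:packing} applies to $\mu$ and $E$ with $s=n-1$. Finally, by the claim and the Besicovitch differentiation theorem, the ratio $\omega_\Omega(B(x,r))/\mu(B(x,r))$ has a positive and finite limit as $r\to0$ at almost every $x\in E$. Hence $0<\Theta^{n-1}_*(\omega_\Omega,x)<\infty$ almost everywhere on $E$.
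\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
By \eqref{eq:upper}, it suffices to show that the set where $0<\Theta^{n-1}_*(\omega_\Omega,\cdot)<\infty=\Theta^{*\,n-1}(\omega_\Omega,\cdot)$ is null. Suppose that it is not. Then it contains a compact set $F$ of positive harmonic measure such that, for some $c,r_0>0$,
$$
\omega_\Omega(B(x,r))\geq cr^{n-1}\quad\text{for }x\in F\text{ and }0<r\leq r_0.
$$
By \eqref{eq:density}, $\HH^{n-1}(F)=0$. In the rest of the proof, constants may depend on $c$ and $\Omega$.

Let $x\in F$ be an $\omega_\Omega$-density point of $F$, and let $r$ be small. For $y\in\partial\Omega\cap B(x,r/2)\setminus F$, put $d(y)=\dist(y,F)$. The ball $B(y,d(y))$ lies in $B(x,r)\setminus F$, and its double contains a ball of radius $d(y)$ centered in $F$. By doubling, $\omega_\Omega(B(y,d(y)))\gtrsim d(y)^{n-1}$. The $5r$-covering lemma then gives
$$
r^{n-1}\lesssim\HH^{n-1}_\infty\big(\partial\Omega\cap B(x,r/2)\setminus F\big)\lesssim\omega_\Omega(B(x,r)\setminus F).
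$$
The last term is $o(\omega_\Omega(B(x,r)))$ as $r\to0$. So $\Theta^{n-1}_*(\omega_\Omega,x)=\infty$, which contradicts $x\in F$.
\end{proof}

\end{document}
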